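\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\al{\alpha}
\def\e{\varepsilon}
\def\ph{\varphi}
\def\la{\lambda}
\def\bs{\backslash}
\def\CT{{\cal T}}
\def\CP{{\cal P}}
\def\CF{{\cal F}}
\def\CO{{\cal O}}
\def\h{{\mathfrak h}}
\def\ord{\mathop{\rm ord}}
\def\diag{\mathop{\rm diag}}
\def\Re{\mathop{\rm Re}}
\def\SO{{\rm SO}}
\def\Sp{{\rm Sp}}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\Box$\medskip}
\newcommand{\sk}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Exotic invariant measures for torus actions\\ on compact quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\pagestyle{myheadings}
\markright{EXOTIC INVARIANT MEASURES...}

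\tableofcontents

\bigskip\bigskip

{\bf Introduction}

\medskip

Consider a connected simple Lie group $G$ with finite center and real rank at least two, and a lattice $\Ga\subset G$. Let $T=AB$ be a maximal torus whose split part $A$ is as large as possible. For uniform $\Ga$ the compact orbits of $T$ on $\Ga\bs G$ are counted by the Lefschetz formula of \cite{Dei}. Each of them carries an invariant measure, and the basic question on this action is which other invariant measures exist. Katok and Spatzier \cite{KS} and Margulis \cite{Mar} conjectured that an ergodic $A$-invariant probability measure is homogeneous, unless it lives on a closed orbit on which the action has an algebraic factor of rank one (see also \cite[Conjecture 4]{Lin}). As $G$ is simple, the conjecture implies:
\begin{itemize}
\item[$(*)$] {\it An ergodic $A$-invariant probability measure on $\Ga\bs G$ is either the Haar measure or is concentrated on a closed orbit of a proper closed subgroup of $G$.}
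\end{itemize}

We prove that $(*)$ is false, even on a compact quotient. For $G=\SO^0(4,2)$ and an explicit uniform lattice $\Ga$, or any lattice commensurable with it, we construct continuum many ergodic $A$-invariant probability measures $\mu$ such that
$$
\mu(xH)=0\quad\mbox{for every closed orbit $xH$ of a closed subgroup $H\neq G$}
$$
(Theorem \ref{third}). The support of $\mu$ is a minimal set of Hausdorff dimension at most $3$, whereas $\dim G=15$, and every element of $A$ has entropy zero on it. This gives a counterexample for a Weyl chamber flow of a closed locally symmetric manifold, which is the setting of \cite{KS} (see sect.~\ref{geom}). The same proof gives such measures, with compact support, on $\Sp_4(\Z)\bs\Sp_4(\R)$.

The orbits are assembled from one reflection and one abelian subgroup of $\Ga$, following an aperiodic labelling of the squares of the plane. The labelling has to satisfy one relation at each vertex. This relation reduces to the $2$-adic identity
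$$
\chi(x^2-y^2)=\begin{cases}\ \ 1,& |x|_2>|y|_2,\\ -1,& |x|_2<|y|_2,\end{cases}
$$
where $\chi$ is the odd part modulo $4$.

For measures of positive entropy $(*)$ is a theorem of Einsiedler and Lindenstrauss \cite{EL}, which follows \cite{KS} and \cite{EKL}. Our examples show that its entropy hypothesis cannot be removed. For orbit closures, exceptions to Margulis's conjectures were found by Maucourant \cite{Mau}, Shapira \cite{Sha} and Tomanov \cite{Tom}. The closest work is that of Wang and Wei \cite{WW}, who construct bounded inhomogeneous orbits of the maximal split torus of $\Sp_{2m}(\R)$ modulo $\Sp_{2m}(\Z)$. These papers leave the conjecture on measures open. Over function fields there are counterexamples to related conjectures \cite{ANL}, \cite{HS}, \cite{LS}.

The function $\chi$ is the paperfolding sequence. Its use here was suggested by \cite{ANL}, \cite{LS} and by the folding of continued fractions \cite{Shal}; for aperiodicity obtained from $p$-adic digits compare \cite{GT}. Extracting root vectors from nearby points of an invariant set is an idea from the isolation theorems \cite{CSD}, \cite{LW}. Our method needs a root system of type $B_2$. It says nothing about ${\rm SL}_n(\R)$, about Littlewood's conjecture, or about Furstenberg's conjecture on the circle.

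\section{A 2-adic subshift}

The first two sections are combinatorial. Write a nonzero $x\in\Z_2$ as $x=2^jx'$ with a unit $x'$. Put $\ord x=j$ and define $\chi(x)=\pm1$ by $x'\equiv\chi(x)$ mod $4$. Then $\chi$ is multiplicative and $\chi(-1)=-1$. Fix a sequence $\e=(\e_j)_{j\ge0}$ of signs in which both signs occur infinitely often, and put $\e(x)=\e_{\ord x}$. Both $\chi$ and $\e$ are locally constant on $\Z_2-\{0\}$.

\begin{lemma}\label{identity}
If $x,y\in\Z_2-\{0\}$ and $\e(x)\ne\e(y)$, then
$$
\e(x)\,\chi(x-y)=\chi(x+y)\,\e(x+y).
$$
\end{lemma}

\prf
The orders of $x$ and $y$ differ. If $\ord x<\ord y$, then $x^2-y^2\in x^2(1+4\Z_2)$, so $\chi(x^2-y^2)=1$, and $\e(x+y)=\e(x)$. Otherwise $\chi(x^2-y^2)=-1$ and $\e(x+y)=\e(y)=-\e(x)$.
\qed

A {\bf configuration} is a quadruple $\omega=(\ph,\psi,\al,\beta)$ of maps $\Z\to\{\pm1\}$. We let $(x,y)\in\Z^2$ act by shifting the four sequences by $x$, $y$, $x-y$ and $x+y$ respectively. Call $(x_0,y_0)\in\Z_2^2$ {\bf generic} if none of $x_0$, $y_0$, $x_0\pm y_0$ lies in $\Z$. Generic points are dense. Each defines a configuration
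\begin{align*}
\ph(k)&=\e(x_0+k), & \al(k)&=\chi(x_0-y_0+k),\\
\psi(k)&=\e(y_0+k), & \beta(k)&=(\chi\e)(x_0+y_0+k),
\end{align*}
and this assignment is $\Z^2$-equivariant. Let $\Omega=\Omega_\e$ be the closure of the set of these configurations in the product topology.

\begin{proposition}\label{shift}
\begin{itemize}
\item[(a)] The action of $\Z^2$ on $\Omega$ is minimal.
\item[(b)] For $\omega\in\Omega$ and $x,y\in\Z$ we have
$$
\big(\ph(x)-\psi(y)\big)\big(\ph(x)\al(x-y)-\beta(x+y)\big)=0.
$$
\item[(c)] The elements of $\Omega$ have $O(R^4)$ different restrictions to $[-R,R]$.
\item[(d)] For $\omega\in\Omega$ the restriction of $\ph$ to the nonnegative integers determines $\e$.
\item[(e)] There are $\omega^0,\omega^1,\omega^2\in\Omega$ which have $\al(0)=\beta(0)=1$ and agree in all entries except the pair $(\ph(0),\psi(0))$. This pair is $(1,-1)$, $(-1,-1)$ and $(1,1)$ respectively.
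\end{itemize}
\end{proposition}

\prf
(a) A nonempty cylinder set $U\subset\Omega$ contains the configuration of a generic point. By local constancy it contains those of all generic points in some coset of $2^j\Z_2^2$. So finitely many shifts of $U$ contain the configurations of all generic points. Their union is closed and hence equals $\Omega$.

(b) For generic points this is Lemma \ref{identity}, and the condition is closed.

(c) Let $2^j$ be the least power of two which is at least $2R+1$. Among the numbers $x_0+k$ with $|k|\le R$ at most one is divisible by $2^j$. At the others $\e$ and $\chi$ depend only on $x_0$ modulo $2^{j+1}$. So each of the four sequences has at most $2^{j+2}$ restrictions.

(d) Among $2^j$ consecutive numbers $x_0+k$ exactly $2^{j-i-1}$ have order $i$, for each $i<j$. So for every $\omega\in\Omega$ the set $\{k\ge0:\ph(k)=1\}$ has density $\sum_{\e_i=1}2^{-i-1}$. This number has a unique binary expansion.

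(e) Let a generic point tend to $(0,0)$. Then the entries with index $k\neq0$ tend to $\e(k),\e(k),\chi(k),(\chi\e)(k)$. So it suffices to obtain the prescribed values of $\e(x_0)$, $\e(y_0)$, $\chi(x_0-y_0)$, $(\chi\e)(x_0+y_0)$ arbitrarily near $(0,0)$. These are open conditions, so genericity is no restriction.

For $\omega^0$ take $x_0,y_0$ of large order with $\e(x_0)=1$ and $\e(y_0)=-1$. By Lemma \ref{identity} the other two values agree, and both change sign when $(x_0,y_0)$ is replaced by its negative. For $\omega^1,\omega^2$ take $x_0=e+d$ and $y_0=e-d$, with $\ord d$ large and $\ord e>\ord d$. Then $\e(x_0)=\e(y_0)=\e(d)$ can be prescribed. Changing the signs of $d$ and $e$ we achieve $\chi(2d)=(\chi\e)(2e)=1$.
\qed

We will use the following standard fact twice.

\begin{lemma}\label{ext}
Let $\pi:\CP\to{\cal Q}$ be a continuous equivariant surjection of compact metrizable $\Z^2$-spaces. Suppose its fibres are the orbits of a group of homeomorphisms of $\CP$ commuting with $\Z^2$. If ${\cal Q}$ is a union of minimal sets, then so is $\CP$.
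\end{lemma}

\prf
Let $p\in\CP$ and let ${\cal Q}_0$ be the minimal set containing $\pi(p)$. A minimal subset $\CP_0$ of $\pi^{-1}({\cal Q}_0)$ maps onto ${\cal Q}_0$. So $p$ lies in a translate of $\CP_0$ under the group, and this translate is minimal.
\qed

\section{Tilings}\label{tilings}

The four {\bf directions} are $E=(1,0)$, $N=(0,1)$, $W=-E$ and $S=-N$. Coordinates in $\Z^3$ are numbered $0,1,2$. Put
$$
D=\big\{k\in\{0,\pm2\}^3:\mbox{ exactly one of $k_1,k_2$ is nonzero}\big\}.
$$

A {\bf tiling} $\tau$ consists of a configuration $\omega\in\Omega$ and a vector $\ell\in\{\pm1\}^2\times\{1\}$ for each unit square of the grid $\Z^2$, subject to the following rule. Crossing the vertical line with abscissa $x$ multiplies $\ell$ by $\diag(\ph(x),-1,1)$, and crossing the horizontal line with ordinate $y$ multiplies it by $\diag(\psi(y),-1,1)$.

The vector $\ell$ may be chosen freely on one square and is then determined everywhere. The tilings form a compact $\Z^2$-space $\CT=\CT_\e$. The fibres of $\CT\to\Omega$ are the orbits of the group of sign changes in the first two coordinates of $\ell$. By Lemma \ref{ext}, $\CT$ is a union of minimal sets.

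Let $z=(x,y)$ be a vertex, and let $\ell_{NE},\ell_{NW},\ell_{SW},\ell_{SE}$ be the vectors of the four squares around it. We attach to the four corners at $z$ the {\bf corner vectors}
\begin{align*}
c_{NW}&=-\beta(x+y)\,\ell_{NW}, & c_{NE}&=\al(x-y)\,\ell_{NE},\\
c_{SW}&=-\al(x-y)\,\ell_{SW}, & c_{SE}&=\beta(x+y)\,\ell_{SE},
\end{align*}
which lie in $\{\pm1\}^3$.

\begin{proposition}\label{corners}
\begin{itemize}
\item[(a)] The four corners of a square with vector $\ell$ carry corner vectors $\pm\ell$, and opposite corners carry opposite vectors.
\item[(b)] At each vertex $z$ there are unique vectors $h_z(X)\in\Z^3$, one for each direction $X$, with $h_z(W)=0$ and
\begin{align*}
h_z(N)-h_z(W)&=c_{NW}, & h_z(E)-h_z(N)&=c_{NE},\\
h_z(W)-h_z(S)&=c_{SW}, & h_z(S)-h_z(E)&=c_{SE}.
\end{align*}
\item[(c)] We have $h_z(X)-h_z(-X)\in D$, and $h_z(E)$ determines $\ph(x)$.
\end{itemize}
\end{proposition}

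\prf
(a) The square whose lower left vertex is $(x,y)$ carries $\pm\al(x-y)\ell$ at the two ends of one diagonal and $\pm\beta(x+y+1)\ell$ at the two ends of the other.

(b) Write $\ph,\psi,\al,\beta$ for the values at $x,y,x-y,x+y$, and let $\ell_{NE}=(s,s',1)$. Then
$$
\ell_{NW}=(\ph s,-s',1),\quad \ell_{SW}=(\ph\psi s,s',1),\quad \ell_{SE}=(\psi s,-s',1).
$$
The sum of the four corner vectors is $\big(s(\ph-\psi)(\ph\al-\beta),0,0\big)$. It vanishes by Proposition \ref{shift}(b), which is the assertion.

(c) We compute
\begin{align*}
h_z(E)-h_z(W)&=\big((\al-\beta\ph)s,\ (\al+\beta)s',\ \al-\beta\big),\\
h_z(N)-h_z(S)&=\big(-(\beta+\al\psi)\ph s,\ (\beta-\al)s',\ -\al-\beta\big).
\end{align*}
Both lie in $D$. The vanishing coordinates of the first vector determine $\al\beta$ and $\al\beta\ph$.
\qed

Five tilings will play a special role. Let $\tau^0$ be the tiling over $\omega^0$ with $\ell_{NE}=(1,1,1)$ at the origin. For a direction $X$ let $\Pi_X$ be the closed half-plane $\{z\in\R^2:z\cdot X\le0\}$. Let $\tau^X$ be the tiling which has the same vectors $\ell$ as $\tau^0$ on the squares in $\Pi_X$, and which lies over $\omega^1$ if $X=E,W$ and over $\omega^2$ if $X=N,S$.

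The corner vectors of $\tau^X$ and $\tau^0$ agree on the squares in $\Pi_X$. On all other squares they differ by the sign of the coordinate number $0$. Let $h(X)$ denote the vectors $h_0(X)$ of $\tau^0$. Up to a common additive constant, the vectors at the origin for $\tau^X$ are obtained from these by replacing the single vector $h(X)$ with $\tilde h(X)$, as in the following table.
\begin{equation}\label{table}
\begin{array}{c|cccc}
X & E & W & N & S\\ \hline
h(X) & (0,2,0) & (0,0,0) & (-1,1,-1) & (-1,1,1)\\
\tilde h(X) & (-2,2,0) & (-2,0,0) & (1,1,-1) & (1,1,1)
\end{array}
\end{equation}

\section{The failure of measure rigidity}

Let $V$ be a real vector space with a symmetric bilinear form $\sk{\,}{\,}$ of signature $(m,2)$, where $m=3$ or $4$. Let $G={\rm O}(V)$, with identity component $G^0$, and let $\Ga\subset G$ be a lattice. We fix a Euclidean norm on $V$ and a left invariant Riemannian metric on $G$.

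Choose vectors $f^X$, indexed by the four directions, such that $\sk{f^X}{f^{X'}}$ is $1$ for $X'=-X$ and $0$ otherwise. Let $U$ be their span. Then $U^\perp$ is positive definite. For $s\in\R^2$ let $a(s)$ multiply $f^X$ by $e^{s\cdot X}$ and fix $U^\perp$. These elements form a maximal split torus $A$. Let
$$
M=\{g\in G: gf^X=\pm f^X\mbox{ for all }X\}\cong\{\pm1\}^2\times{\rm O}(m-2).
$$
This group meets every component of $G$, and $AM$ is the stabilizer of the four lines $\R f^X$. With $B=M^0$ the group $T=AB$ is a maximal torus, of dimension $m-1$.

Let $\Lambda\subset\Z^3$ be the group of vectors whose coordinates all have the same parity. We {\bf assume} that a homomorphism $\rho:\Lambda\to\Ga$ and an isotropic vector $p\neq0$ are given, with the following properties.
\begin{itemize}
\item[{\bf (A1)}] For $c\in\{\pm1\}^3$ the operator $\rho(c)+\rho(-c)$ is a scalar.
\item[{\bf (A2)}] The vector $p$ is a limit of non-isotropic vectors $n$ such that the reflection in $n^\perp$ lies in $\Ga$.
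\item[{\bf (A3)}] For $k\in D$ we have $\sk{p}{\rho(k)p}\ne0$, and the lines $\R\rho(k)p$, $k\in D$, are pairwise distinct.
\end{itemize}
If $\rho(c)+\rho(-c)=2\kappa$, then $\sk{v}{\rho(c)v}=\kappa\sk vv$ for all $v\in V$. With the notation of (\ref{table}) put $q^X=\rho(h(X))p$ and $\tilde q^X=\rho(\tilde h(X))p$. By (A1) and (A3) the pairs $q^E,q^W$ and $q^N,q^S$ span two mutually orthogonal hyperbolic planes. Let $w^X$ be the component of $\tilde q^X$ orthogonal to both planes. The last assumption is
\begin{itemize}
\item[{\bf (A4)}] The four vectors $w^X$ span the orthogonal complement of the two planes, and $\sk{w^X}{w^{X'}}\neq0$ whenever $X\perp X'$.
\end{itemize}

\medskip

\noindent{\bf Example 1 (a compact quotient):}
Let $\CO=\Z[\sqrt2]$, $\theta=2^{1/4}$ and $\zeta=e^{2\pi i/3}$. Consider $V=\C^3$ as a real vector space with the form
$$
\sk{z}{z'}=\Re\big(-\sqrt2\,z_0\bar z_0'+z_1\bar z_1'+z_2\bar z_2'\big)
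$$
of signature $(4,2)$. Let $\Ga$ be the stabilizer of $\CO[\zeta]^3$, which is a free $\CO$-module of rank six. On this module $2\sk{\,}{\,}$ takes values in $\CO$, and the Galois conjugate form is positive definite. So $\Ga$ is a uniform lattice \cite{BHC}. Put
$$
\rho(k)=\diag(\zeta^{k_0},\zeta^{k_1},\zeta^{k_2}),\qquad p=(\theta,1,1).
$$
Then (A1) holds with the scalar $-1$. Further
$$
\sk{p}{\rho(k)p}=\Re(-2\zeta^{k_0}+\zeta^{k_1}+\zeta^{k_2})=\pm\tfrac32\qquad(k\in D).
$$
The elements of $D$ are distinct modulo $3$, so (A3) follows.

For (A2) note that $\eta=(\theta+1)/(\theta-1)>1$ is a unit of $\Z[\theta]$ of norm one over $\CO$. Write $\eta^j=b+a\theta$ with $a,b\in\CO$. Then $b^2-\sqrt2\,a^2=1$, and $a\theta/b\to1$ as $j\to\infty$. For infinitely many $j$ we have $\eta^j\equiv1$ mod $2$. For these $j$ the vector
$$
n=\Big(\frac a{\sqrt2},\ \frac{b+1}2,\ \frac{b-1}2\Big)
$$
lies in $\CO^3$ and has $\sk nn=1$. So the reflection $v\mapsto v-2\sk vn n$ lies in $\Ga$. Finally $2n/b\to p$.

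For (A4) put $e_1=((\zeta-1)\theta,0,0)$ and $e_2=((\zeta-\zeta^2)\theta,0,0)$. By (\ref{table}) the difference $\tilde q^X-q^X$ is $e_1$ for $X=E,W$ and $e_2$ for $X=N,S$. The vector $e_1$ has product $3$ with $q^E,q^W$ and product $0$ with $q^N,q^S$, and for $e_2$ it is the other way round. Since $\sk{q^E}{q^W}=\sk{q^N}{q^S}=-\frac32$, we get
$$
w^E=w^W=e_1+2(q^E+q^W),\qquad w^N=w^S=e_2+2(q^N+q^S).
$$
From $\sk{e_1}{e_1}=\sk{e_2}{e_2}=-6$ and $\sk{e_1}{e_2}=-3$ we find that $w^E,w^N$ have the Gram matrix $\left(\begin{smallmatrix}6&-3\\-3&6\end{smallmatrix}\right)$. This gives (A4).

\medskip

\noindent{\bf Example 2 (the symplectic group):}
Let $Q(v)=-2v_0^2+v_1^2+v_2^2$ on $\R^3$, with bilinear form $Q(v,v')$. On $V=\R\oplus\R\oplus\R^3$ take the quadratic form $2xy+Q(v)$ of signature $(3,2)$, and let $\Ga$ be the stabilizer of $\Z^5$. The form is split over $\Q$. So $\Ga$ is commensurable with the image of $\Sp_4(\Z)$ under an isogeny $\Sp_4(\R)\to G^0$. Put $p=(0,1,0)$ and
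$$
\rho(k)(x,y,v)=\big(x-Q(v,k)-\tfrac12yQ(k),\ y,\ v+yk\big).
$$
This defines a homomorphism $\Lambda\to\Ga$, as $Q$ is even on $\Lambda$. Since $Q$ vanishes on $\{\pm1\}^3$, (A1) holds with the scalar $2$. The vectors $n=(0,j,(0,1,0))$, $j\in\Z$, have $\sk nn=1$, and $n/j\to p$ gives (A2).

We have $\rho(k)p=(-\frac12Q(k),1,k)$. So the lines $\R\rho(k)p$, $k\in\Lambda$, are all distinct, and $Q=\pm4$ on $D$ gives (A3). As $m=3$, condition (A4) only asks that $w^X\neq0$. Now $\tilde q^X$ is isotropic, and by (A1) it is orthogonal to $q^{X'}$ for $X'\perp X$. If $w^X$ were zero, $\tilde q^X$ would be proportional to $q^X$ or to $q^{-X}$. This is excluded by (\ref{table}).

\medskip

We return to the general case. Choose $n$ as in (A2) close to $p$. The number $\delta=\frac12\sk nn$ is small and nonzero, and the reflection is
$$
rv=v-\delta^{-1}\sk vn n.
$$
How close $n$ has to be to $p$ depends neither on $\e$ nor on the tiling. Unless stated otherwise, the constants implied by $O(\cdot)$ and $\asymp$ are independent of $n$, $\e$ and the tiling.

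\begin{lemma}\label{commute}
For $c\in\{\pm1\}^3$ the elements $r\rho(c)r$ and $\rho(c)$ commute.
\end{lemma}

\prf
Let $\rho(c)+\rho(-c)=2\kappa$ and $J=\rho(c)-\kappa$. Then $J$ is skew-adjoint and $J^2=\kappa^2-1$. Write $r=1-2\pi$, where $\pi$ is the orthogonal projection to $\R n$. As $\pi J\pi=0$, we have $rJr=J-2(\pi J+J\pi)$. This commutes with $J$ because $J^2$ is a scalar.
\qed

Let $\tau$ be a tiling. For a vertex $z$ and a direction $X$ put
$$
P_{z,X}=\rho(h_z(X))\ r\ \rho(-h_{z+X}(-X))\in\Ga.
$$
Then $P_{z+X,-X}=P_{z,X}^{-1}$. Consider the square with lower left vertex $z$ and vector $\ell$. By Proposition \ref{corners} the product $P_{z,E}P_{z+E,N}P_{z+E+N,W}P_{z+N,S}$ around it is conjugate to
$$
r\rho(c')\,r\rho(-c)\,r\rho(-c')\,r\rho(c),\qquad\mbox{where } c,c'\in\{\pm\ell\}.
$$
This is the commutator of $r\rho(c')r$ and $\rho(-c)$, which is trivial by Lemma \ref{commute}. Hence there is a family $(\ga_z)_{z\in\Z^2}$ in $\Ga$ with
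$$
\ga_{z+X}=\ga_zP_{z,X}.
$$
We call it a {\bf development} of $\tau$. It is unique up to left multiplication by an element of $\Ga$.

Put $n_z^X=\rho(h_z(X))n$. The vectors $h_z(X)$ lie in a fixed finite set. So $\|n_z^X\|\asymp1$, and (A1), (A3) and Proposition \ref{corners} give
\begin{equation}\label{gram}
|\sk{n_z^X}{n_z^{-X}}|\asymp1,\qquad \sk{n_z^X}{n_z^{X'}}=O(\delta)\quad\mbox{for }X'\neq-X.
\end{equation}
Moreover
\begin{equation}\label{rankone}
P_{z,X}v=\rho_{z,X}v-\delta^{-1}\sk{v}{n_{z+X}^{-X}}\,n_z^X,
\end{equation}
where $\rho_{z,X}=\rho(h_z(X)-h_{z+X}(-X))$ lies in a fixed finite set.

\begin{proposition}\label{lines}
There are vectors $\xi_z^X=n_z^X+O(\delta)$ with the following properties.
\begin{itemize}
\item[(a)] $P_{z,X}\,\xi^X_{z+X}=\la\,\xi_z^X$ with $|\la|\asymp|\delta|^{-1}$.
\item[(b)] For $X'\perp X$ we have $P_{z,X'}\,\xi^X_{z+X'}=\la'\,\xi_z^X$ with $|\la'|\asymp1$.
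\item[(c)] $\sk{\xi_z^X}{\xi_z^{X'}}=0$ for $X'\neq-X$, and $|\sk{\xi_z^X}{\xi_z^{-X}}|\asymp1$.
\item[(d)] For a development $(\ga_z)$ the line $L^X=\R\ga_z\xi_z^X$ does not depend on $z$. It is the limit of the lines $\R\ga_{jX}n^X_{jX}$ as $j\to\infty$.
\item[(e)] The $\xi_z^X$ are compatible with shifts of the tiling. If two tilings have the same $h_z$ for $|z|\le R$, then their vectors $\xi_0^X$ differ by $O(2^{-R})$.
\end{itemize}
\end{proposition}

\prf
Fix $X$. By (\ref{gram}) there is $b>0$, independent of $n$, such that $|\sk{v}{n_z^{-X}}|\ge b$ on the closed ball ${\cal B}_z$ of radius $b$ around $n_z^X$. For $v\in{\cal B}_{z+X}$ put
$$
\Phi_z(v)=n_z^X-\delta\,\frac{\rho_{z,X}v}{\sk{v}{n_{z+X}^{-X}}}.
$$
By (\ref{rankone}) we have $P_{z,X}v=-\delta^{-1}\sk{v}{n^{-X}_{z+X}}\Phi_z(v)$. Further $\Phi_z(v)=n_z^X+O(\delta)$, and $\Phi_z$ has Lipschitz constant $O(\delta)$. So for small $\delta$ it maps ${\cal B}_{z+X}$ to ${\cal B}_z$ with Lipschitz constant at most $\frac12$. Define
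$$
\xi_z^X=\lim_{j\to\infty}\Phi_z\Phi_{z+X}\cdots\Phi_{z+(j-1)X}\,(n^X_{z+jX}).
$$
Then $\xi_z^X=\Phi_z(\xi^X_{z+X})$. This gives the estimate for $\xi_z^X$, as well as (a), (e) and the limit formula in (d).

For (b) put $\sigma_z=\xi_z^X\wedge P_{z,X'}\xi^X_{z+X'}\in\bigwedge^2V$. We have $P_{z,X}P_{z+X,X'}=P_{z,X'}P_{z+X',X}$. So by (a),
$$
\big({\textstyle\bigwedge^2}P_{z,X}\big)\,\sigma_{z+X}=\la_1\la_2\,\sigma_z\qquad\mbox{with }|\la_1\la_2|\asymp|\delta|^{-2}.
$$
By (\ref{rankone}), $P_{z,X}$ is the sum of an operator of norm $O(1)$ and one of rank one and norm $O(|\delta|^{-1})$. Hence $\bigwedge^2P_{z,X}$ has norm $O(|\delta|^{-1})$. For small $\delta$ we get $\|\sigma_z\|\le\frac12\|\sigma_{z+X}\|$. As $\sigma_z$ is bounded in $z$, it vanishes. This is the proportionality in (b), and it completes the proof of (d).

By (\ref{gram}) we have $\sk{\xi^X_{z+X'}}{n^{-X'}_{z+X'}}=O(\delta)$. So (\ref{rankone}) gives $\la'=O(1)$. The same estimate for the inverse $P_{z+X',-X'}$ gives $1/\la'=O(1)$.

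Finally let $X'\ne-X$. Since $P_{z,X}$ is an isometry, (a) and (b) show that for small $\delta$
$$
|\sk{\xi^X_{z+X}}{\xi^{X'}_{z+X}}|\ge2\,|\sk{\xi^X_z}{\xi^{X'}_z}|.
$$
These products are bounded in $z$, so they vanish. The rest of (c) follows from (\ref{gram}).
\qed

Take the development with $\ga_0=1$ and define the set of {\bf frames}
$$
\CF(\tau)=\{g\in G: gf^X\in L^X\mbox{ for all }X\}.
$$
By Proposition \ref{lines}(c) and Witt's theorem this is a coset of $AM$. The frames with $\|gf^X\|=\|gf^{-X}\|$ for all $X$ form a coset $F(\tau)$ of $M$, and $\CF(\tau)=F(\tau)A$. For $g\in F(\tau)$ we have $\|gf^X\|\asymp1$.

A compact $A$-minimal set $Y\subset\Ga\bs G$ will be called {\bf thin} if there is a compact set $C\subset T$ such that, for every $R\ge1$, the set $Y$ lies within distance $O(2^{-R})$ of a union of $O(R^4)$ sets of the form $yC$. Here the constants may depend on $Y$.

\begin{proposition}\label{minimal}
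For every tiling $\tau$ and every $g\in\CF(\tau)$ the closure of the orbit $\Ga gA$ is a compact minimal set, and it is thin. All its points are of the form $\Ga g'$ with $g'\in\CF(\tau')$ and $\tau'\in\CT$.
\end{proposition}

\prf
The coset $F(\tau)\in G/M$ is a smooth function of the quadruple $(\xi_0^X)$, which depends continuously on $\tau$. So
$$
\CP=\{(\tau,g):\tau\in\CT,\ g\in F(\tau)\}
$$
is compact. Let $\tau_z$ be the shift of $\tau$ which moves $z$ to the origin. For $(\tau,g)\in\CP$ we have $\ga_z^{-1}g\in\CF(\tau_z)$ by Proposition \ref{lines}(d). Hence there is a unique $s_z\in\R^2$ with
$$
g_z:=\ga_z^{-1}g\,a(s_z)\in F(\tau_z).
$$
The maps $(\tau,g)\mapsto(\tau_z,g_z)$ define a continuous action of $\Z^2$ on $\CP$ which commutes with $M$. By Lemma \ref{ext}, $\CP$ is a union of minimal sets.

We have $g_{z+X}=P_{z,X}^{-1}\,g_z\,a(s_{z+X}-s_z)$. Apply this to $f^X$ and to $f^{X'}$ with $X'\perp X$, and compare norms. Parts (a) and (b) of Proposition \ref{lines} give
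$$
s_{z+X}-s_z=tX+O(1),\qquad t=\log|\delta|^{-1}.
$$
For small $\delta$ the error has length at most $t/10$. If $s\in\R^2$ has distance at least $2t$ from $s_z$, then adding a suitable $tX$ to $s_z$ reduces the distance by at least $t/2$. So $s_{z+X}$ is closer to $s$ than $s_z$ by at least $2t/5$. It follows that every $s$ has distance at most $2t$ from some $s_z$, and then
$$
\Ga g\,a(s)=\Ga g_z\,a(s-s_z),\qquad|s-s_z|\le2t.
$$

We may assume $g\in F(\tau)$. Let $\CP_0$ be the minimal set containing $(\tau,g)$, and let
$$
Y=\{\Ga g'a:(\tau',g')\in\CP_0,\ a\in A\}.
$$
By the above we may restrict $a$ to the compact set $C_0=\{a(s):|s|\le2t\}$. So $Y$ is compact. The orbit $\Ga g'A$ contains all the points $\Ga g'_z$, and the $\Z^2$-orbit of $(\tau',g')$ is dense in $\CP_0$. Hence every $A$-orbit in $Y$ is dense in $Y$.

By Proposition \ref{shift}(c) there are $O(R^4)$ possibilities for $(h_z)_{|z|\le R}$. By Proposition \ref{lines}(e) all the sets $F(\tau')$ therefore lie within distance $O(2^{-R})$ of $O(R^4)$ cosets of $M$. Each of these is a finite union of cosets of $B$. So $Y$ is thin, with $C=BC_0$ and constants depending on $n$.
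\qed

Call a compact $A$-minimal set $Y$ {\bf exotic} if it is thin and every closed subgroup $H\supset A$ which has a closed orbit meeting $Y$ is open. We recall that a closed orbit $yH$ is an embedded submanifold, homeomorphic to the quotient of $H$ by the stabilizer of $y$.

\begin{theorem}\label{first} (Failure of rigidity, first version)
Under the assumptions (A1)--(A4) the space $(\Ga\cap G^0)\bs G^0$ contains continuum many exotic minimal sets.
\end{theorem}

\prf
Choose $g\in F(\tau^0)\cap G^0$, put $y=\Ga g$, and let $Y=Y_\e$ be the closure of $yA$. By Proposition \ref{minimal} it is a thin minimal set. It lies in the component $(\Ga\cap G^0)\bs G^0$ of $\Ga\bs G$. We identify the Lie algebra of $G$ with $\bigwedge^2V$ by
$$
(v_1\wedge v_2)v=\sk{v}{v_1}v_2-\sk{v}{v_2}v_1.
$$

We first compare $\tau^0$ with $\tau^X$. Given a development, attach the element $\ga_z\rho(h_z(X'))$ to the half-edge which leaves $z$ in the direction $X'$. The two halves of an edge then differ by the right factor $r$. The two half-edges bounding a corner differ by the right factor $\rho(\pm c)$, where $c$ is the corner vector.

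The tilings $\tau^0$ and $\tau^X$ have the same corner vectors on the squares in $\Pi_X$. So there is a development of $\tau^X$ which attaches to all half-edges in $\Pi_X$ the same elements as the development of $\tau^0$ with $\ga_0=1$. The three rays from the origin in the directions $X'\neq X$ lie in $\Pi_X$. By the limit formula of Proposition \ref{lines}(d) the two developments have the same lines $L^{X'}$ for $X'\neq X$. Let $\tilde L^X$ be the fourth line for $\tau^X$. By (\ref{table}),
\begin{equation}\label{approx}
L^{X}=\R\big(\rho(h(X))n+O(\delta)\big),\qquad
\tilde L^X=\R\big(\rho(\tilde h(X))n+O(\delta)\big).
\end{equation}

The line $g^{-1}\tilde L^X$ is isotropic, orthogonal to $f^{X'}$ for $X'\perp X$, and not orthogonal to $f^{-X}$. So it is spanned by
$$
f^X+u^X-\tfrac12\sk{u^X}{u^X}f^{-X}\qquad\mbox{for some }u^X\in U^\perp.
$$
The vector $gu^X$ is the component of a generator of $\tilde L^X$ orthogonal to the four lines of $\tau^0$. As $n\to p$, the generators in (\ref{approx}) tend to $q^X$ and $\tilde q^X$. The conditions in (A4) are open and invariant under scaling. Therefore, for $n$ close to $p$,
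\begin{equation}\label{span}
\mbox{the $u^X$ span $U^\perp$, and $\sk{u^X}{u^{X'}}\neq0$ for $X\perp X'$.}
\end{equation}

Put $\nu^X=f^{-X}\wedge u^X$. The element $\exp\nu^X$ fixes $f^{X'}$ for $X'\neq X$ and maps $f^X$ to the above generator of $g^{-1}\tilde L^X$. So $g\exp\nu^X\in\Ga\,\CF(\tau^X)$. By Proposition \ref{minimal} the orbit closure of $y\exp\nu^X$ is a minimal set. On the other hand
\begin{equation}\label{asym}
y\exp(\nu^X)\,a(-jX)=y\,a(-jX)\exp(e^{-j}\nu^X).
\end{equation}
Letting $j\to\infty$ we see that this minimal set meets $Y$. Hence it equals $Y$, and $y\exp\nu^X\in Y$.

Now let $H\supset A$ be a closed subgroup, with Lie algebra $\h$, which has a closed orbit meeting $Y$. By minimality this orbit contains $Y$. Choose a subsequence along which $y\,a(-jX)$ converges to some $y_\infty\in Y$. The points (\ref{asym}) lie in $Y$ and converge to $y_\infty$ as well. As the orbit is embedded, we can write
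$$
y\,a(-jX)=y_\infty b_j,\qquad y\,a(-jX)\exp(e^{-j}\nu^X)=y_\infty b_j',
$$
with $b_j,b_j'\in H$ tending to $1$. The stabilizer of $y_\infty$ in $G$ is discrete. So $\exp(e^{-j}\nu^X)=b_j^{-1}b_j'\in H$ for large $j$. Conjugating by $A$ we get $\exp(\la\nu^X)\in H$ for all $\la>0$, whence $\nu^X\in\h$.

For $X\perp X'$ we have
$$
[\nu^X,\nu^{X'}]=\sk{u^X}{u^{X'}}\,f^{-X}\wedge f^{-X'}.
$$
By (\ref{span}) these brackets, together with the Lie algebra of $A$, span $\bigwedge^2U$. This algebra acts irreducibly on $U$ and trivially on $U^\perp$. So $\h$ contains $U\wedge u^X$ for every $X$, and by (\ref{span}) it contains $U\wedge U^\perp$. Finally, for $u,u'\in U^\perp$ we have $[f^E\wedge u,f^W\wedge u']\equiv u\wedge u'$ modulo $\bigwedge^2U$. Thus $\h=\bigwedge^2V$, so $H$ is open and $Y$ is exotic.

It remains to vary $\e$, keeping $n$ fixed. Let $\tau\in\CT_\e$ be any tiling. The line $\R\xi_0^E$ is within $O(\delta)$ of $\R\rho(h_0(E))n$, and $h_0(E)\in D$. By (A3) this line determines $h_0(E)$. It therefore determines $P_{0,E}=\rho(h_0(E))r$ and the next line $\R\xi_E^E=P_{0,E}^{-1}\R\xi_0^E$. Inductively it determines all $h_{jE}(E)$, $j\ge0$. By Propositions \ref{corners}(c) and \ref{shift}(d) it determines $\e$.

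If $\Ga g_0\in Y_\e$, then one of the countably many lines $\R\ga g_0f^E$, $\ga\in\Ga$, equals $\R\xi_0^E$ for some tiling in $\CT_\e$. So a given point lies in $Y_\e$ for only countably many $\e$. There are continuum many sequences $\e$, and the theorem follows.
\qed

The definition of an exotic set makes sense for any connected group with finite center which is locally isomorphic to $G^0$. We write $A$ and $T$ for the connected subgroups with the same Lie algebras as before. The second version removes the dependence on the particular group and lattice.

\begin{theorem}\label{second} (Failure of rigidity, second version)
Let $G=\SO^0(4,2)$ and let $\Ga\subset G$ be commensurable with the uniform lattice of Example 1. Or let $G=\Sp_4(\R)$ and let $\Ga$ be commensurable with $\Sp_4(\Z)$. Then $\Ga\bs G$ contains continuum many exotic minimal sets.
\end{theorem}

\prf
By the two examples, $\Ga\bs G$ is linked to a space as in Theorem \ref{first} by a chain of finite coverings. Each covering $\pi:\Ga_1\bs G_1\to\Ga_2\bs G_2$ in the chain is induced by an isogeny of connected groups, possibly the identity. The image of a minimal set is minimal. Over a compact minimal set there is at least one minimal set, and there are only finitely many, since each maps onto it. So it suffices to show that a compact minimal set $Y_1$ is exotic if and only if $Y_2=\pi(Y_1)$ is.

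For thinness this is clear. For the other condition we may restrict to connected groups $H$, since the components of a closed orbit are closed orbits of the identity component. The map $\pi$ is proper, so the image of a closed orbit meeting $Y_1$ is a closed orbit of the same dimension meeting $Y_2$. Conversely, take a closed orbit meeting $Y_2$. The components of its preimage are closed orbits of a group with the same Lie algebra, and one of them meets $Y_1$.
\qed

The third version is the statement on measures announced in the introduction.

\begin{theorem}\label{third} (Failure of rigidity, third version)
Let $G$ and $\Ga$ be as in Theorem \ref{second}. There are continuum many ergodic $A$-invariant probability measures $\mu$ on $\Ga\bs G$, with pairwise disjoint compact supports, such that:
\begin{itemize}
\item[(a)] The support of $\mu$ is a minimal set of Hausdorff dimension at most $\dim T$. This bound is $3$ for $\SO^0(4,2)$ and $2$ for $\Sp_4(\R)$.
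\item[(b)] Every element of $A$ has entropy zero with respect to $\mu$.
\item[(c)] Every closed orbit of a closed subgroup $H\ne G$ has $\mu$-measure zero.
\end{itemize}
In particular, $(*)$ fails for $\Ga\bs G$.
\end{theorem}

\prf
Let $Y$ be exotic. Since $A$ is abelian, $Y$ carries an ergodic invariant probability measure $\mu$. By minimality its support is $Y$. Distinct minimal sets are disjoint.

(a) As $Y$ is thin, it is covered by $O(R^42^{R\dim T})$ balls of radius $O(2^{-R})$.

(b) Fix $a\in A$ and $\eta>0$. Every point of $Y$ is of the form $ycb$. Here $y$ is one of $O(R^4)$ points, $c\in C$, and $b\in G$ has distance $O(2^{-R})$ from $1$. Since $a$ commutes with $T$, we have
$$
ycb\,a^i=y\,a^ic\,(a^{-i}ba^i).
$$
We can choose $R=O(j)$, with a constant depending on $a$ and $\eta$, such that $a^{-i}ba^i$ is $\eta$-close to $1$ for $0\le i\le j$. Now replace $c$ by a point of a fixed finite $\eta$-net in $C$. We obtain $O(j^4)$ orbit segments which follow all orbit segments of length $j$ in $Y$ within distance $2\eta$. So $a$ has topological entropy zero on $Y$, and (b) follows from the variational principle.

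(c) Suppose not. A closed orbit has only countably many components. So we can choose a closed orbit $Z=xH$ of a connected closed subgroup $H\neq G$, with $\mu(Z)>0$ and of least possible dimension. For $a\in A$ the translate $Za$ is a closed orbit of $a^{-1}Ha$, and it has the same measure.

The intersection of closed orbits of two groups $H_1,H_2$ is, near each of its points, an orbit of $H_1\cap H_2$. Hence it is a countable union of closed orbits of $(H_1\cap H_2)^0$. So two distinct translates of $Z$ meet in a countable union of closed orbits of smaller dimension, which is a null set. It follows that $Z$ has only finitely many translates.

The group $A$ has no proper subgroup of finite index, so $ZA=Z$. As $Z$ is a submanifold, this gives $A\subset H$. But $Z$ meets the exotic set $Y$, so $H$ is open and therefore $H=G$. This is a contradiction.

By (a) the measure $\mu$ is not the Haar measure. Together with (c) this contradicts $(*)$.
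\qed

\section{Geometric interpretation}\label{geom}

Let $G=\SO^0(4,2)$ and let $\Ga$ be a torsion free subgroup of finite index in the lattice of Example 1. Choose a maximal compact subgroup $K$ such that the orbit of $A$ through the base point of $G/K$ is a flat. From now on $M$ denotes the centralizer of $A$ in $K$. Then $\Ga\bs G/K$ is a closed irreducible locally symmetric manifold of dimension $8$ and rank $2$. The action of $A\cong\R^2$ on $\Ga\bs G/M$ is its {\bf Weyl chamber flow}. It is one of the standard Anosov actions of \cite{KS}, and its orbits project to the maximal flats.

In these terms the construction joins points of the symmetric space along the edges of a square grid. Each edge has length about $\log|\delta|^{-1}$, up to the normalization of the metric. The edges at a vertex are related by elements of $\rho(\Lambda)$. Lemma \ref{commute} says that the squares close up, and Lemma \ref{identity} says that they fit together at the vertices. Proposition \ref{lines} then finds a flat which follows the grid. The five special tilings give flats which branch along walls, and this branching keeps the flat out of all proper closed orbits.

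\begin{proposition}
The Weyl chamber flow on $\Ga\bs G/M$ has an ergodic invariant probability measure whose support is a minimal set of Hausdorff dimension two. The support is disjoint from the image of every closed orbit of a proper closed subgroup containing $A$, and in particular from all compact orbits of the flow.

The manifold $\Ga\bs G/K$ contains a maximal flat which lies in no proper compact immersed totally geodesic submanifold, and whose closure has Hausdorff dimension two.
\end{proposition}

\prf
Let $Y$ and $\mu$ be as in the proof of Theorem \ref{third}, and project them. As $B\subset M\subset K$, the sets $yC$ project to pieces of orbits of the flow, and to pieces of flats. So by thinness both images of $Y$ have Hausdorff dimension at most two. Both contain an immersed plane, so the dimension is exactly two.

Suppose the image in $\Ga\bs G/M$ of a closed orbit $xH$ with $H\supset A$ meets that of $Y$. Then $xHm$ meets $Y$ for some $m\in M$. This is a closed orbit of $m^{-1}Hm\supset A$, so $H=G$. A compact orbit of the flow is the image of a closed orbit of $AM$, so it is disjoint from the image of $Y$.

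Finally let $\Ga g\in Y$ and consider the flat $gAK/K$. The closure of its image in $\Ga\bs G/K$ is the image of $Y$. Suppose the flat projects into a proper compact totally geodesic submanifold. By Baire's theorem it then lies in a single lift $X_1\subset G/K$ of that submanifold. The $\Ga$-translates of $X_1$ form a locally finite family. So, if $gHg^{-1}$ denotes the stabilizer of $X_1$, the orbit $\Ga gH$ is closed. The transvections along geodesics of $X_1$ preserve $X_1$, which gives $A\subset H$. As $Y$ is exotic we get $H=G$, which is impossible.
\qed

\end{document}
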